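\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\bom}{\boldsymbol\omega}
\newcommand{\bet}{\boldsymbol\eta}
\newcommand{\bk}{\mathbf k}
\newcommand{\bx}{\mathbf x}
\newcommand{\CS}{\mathcal S}
\newcommand{\CC}{\mathcal C}
\newcommand{\CX}{\mathcal X}
\newcommand{\CO}{\mathcal O}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\lu}{\langle}
\newcommand{\ru}{\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Overlapping of spectral bands]{Overlapping of spectral bands of periodic Schr\"odinger operators}
\author{Claude}
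\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a potential in $\R^d$, $d\ge3$, periodic with respect to an arbitrary lattice. We prove that for large $\la$ at least $c\la^{(d-1)/4}$ spectral bands of $-\Delta+V$ contain the interval of radius $c\la^{(3-d)/4}$ centred at $\la$; a power of $\ln\la$ is lost when $d\equiv1\pmod4$. If $d\le5$, the potential only has to be bounded. If $d\ge6$, we assume that $V\in C^s$ with $s>(d+1)(d-3)/2$.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the high energy spectrum of the operator
\begin{equation}\label{H}
H=-\Delta+V(\bx),\qquad \bx\in\R^d,
\end{equation}
with a real periodic potential. The Bethe--Sommerfeld conjecture asserts that for $d\ge2$ this spectrum contains a half-line. It was settled for $d=2$ in \cite{PoS}, \cite{DT}, for $d=3$ in \cite{S1}, \cite{S2}, and for $d=4$ and smooth $V$ in \cite{HM}. Rational lattices were treated in \cite{S1}, and singular potentials with $d\le3$ in \cite{K}. L.~Parnovski \cite{P} proved the conjecture for smooth potentials in all dimensions and for all lattices. The approach of O.~Veliev \cite{V} applies to potentials in the Sobolev space of order $s\ge\frac{3d-1}2(3^d+d+2)+\frac{d3^d}4+d+6$. Pseudo-differential perturbations were considered in \cite{BP}, \cite{PS3}, \cite{I2}.

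The quantitative side of the problem is described by two functions: the number $m(\la)$ of bands containing $\la$, and the largest $t=\zeta(\la)$ for which $[\la-t,\la+t]$ lies in one band. For $d\le4$ and smooth $V$ it is known (\cite{DT}, \cite{S1}, \cite{S2}, \cite{PS2}) that
\begin{equation}\label{good}
m(\la)\gg\la^{\frac{d-1}4},\qquad \zeta(\la)\gg\la^{\frac{3-d}4}.
\end{equation}
Stronger bounds hold for rational lattices, see \cite{S1}, \cite{SS}. For a general lattice and $d\ge5$, the best estimates we know of are those of \cite{P}:
\begin{equation}\label{old}
m(\la)\ge1,\qquad \zeta(\la)\gg\la^{\frac{1-d}2}.
\end{equation}
The introduction of \cite{P} expresses doubt that \eqref{good} survives in high dimensions.

We show that it does (Theorem \ref{main}), with a logarithmic loss when $d\equiv1\pmod 4$. Thus both bounds \eqref{old} are improved by the factor $\la^{(d-1)/4}$, up to this loss. We also need much less smoothness. In dimensions $4$ and $5$ we obtain the Bethe--Sommerfeld conjecture for all bounded potentials, which appears to be new. For $d\ge6$ the number of derivatives required is quadratic in $d$ rather than exponential. We do not prove that the exponents in \eqref{good} are optimal; as far as we know, this is open even for $V=0$. Bounded potentials with $d\ge6$ are not covered.

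Let us describe the argument informally. Write $\la=\rho^2$, and let $N_V(\la,\bk)$ be the eigenvalue counting function at quasi-momentum $\bk$. Bands overlap when this function varies with $\bk$, so it is enough to find a large non-constant Fourier coefficient of $N_V(\la,\cdot)$. For $V=0$ the coefficients are Bessel functions of size $\rho^{(d-1)/2}$. This strategy goes back to \cite{DT}. In \cite{HM} and \cite{PS2} it is carried out with errors of order $\rho^{d-3+\ep}$, which forces $d\le4$.

We compute the Fourier coefficients directly. The coefficient with label $\bg$ is an average of the spectral function at points $\bx$, $\bx+\bg$, so it is governed by the amplitude of moving by $\bg$ in time $t$. After the high frequencies of $V$ are removed, the momentum of a fast particle keeps almost the same direction for times up to any power of $\rho$. Such a particle never comes back, and only short times contribute. For these the Dyson series suffices. No separation into resonant and non-resonant eigenvalues is needed. For $d\le5$ the same absence of returns allows us to restore the high frequencies without any smoothness.

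Several ingredients have predecessors. V.~Ivrii \cite{I1} combined long time propagation with a Tauberian argument to study the spectral function on the diagonal for smooth coefficients. L.~Parnovski and R.~Shterenberg \cite{PSh} obtained, for smooth $V$, its complete expansion off the diagonal in non-degenerate directions. They also remark that their formula (2.10) persists in degenerate directions, such as those of the periods. For smooth $V$ and fixed $\bg$, Theorem \ref{coef}(a) below is close to that remark, and we claim no priority in this case; we have not seen it applied to band overlapping. Lemma \ref{chain} is a separation lemma of the type used by J.~Bourgain \cite{B}, and its proof adapts P.~Lochak's approach \cite{L} to Nekhoroshev's theorem. Lemma \ref{finite} plays the role of the reduction to invariant subspaces in \cite{P}. Lemma \ref{gamma} develops the finite difference argument of \cite{PS1} and \cite{KSS}, where the losses for $d\equiv1\pmod4$ are $\rho^{-\ep}$ and $\exp(-C(\ln\ln\rho)^4)$ respectively. No results of these papers are used in the proofs.

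Section 2 contains the notation and the statements, and section 3 two facts about lattices. In section 4 we pass to finite matrices and prove that long times are negligible. The Fourier coefficients for truncated potentials are computed in section 5. Section 6 deals with bounded potentials, and section 7 completes the proofs.

\section{Preliminaries}

Let $d\ge3$ and let $\Gamma\subset\R^d$ be the lattice of periods. Its dual $\Gamma^\dagger$ consists of all $\bth$ with $\lu\bth,\bg\ru\in2\pi\Z$ for every $\bg\in\Gamma$, and $\CO$ is a fundamental cell of $\Gamma^\dagger$. We write $V=\sum_{\bth\in\Gamma^\dagger}V_{\bth}e^{i\lu\bth,\bx\ru}$, and use the same letter for the matrix $(V_{\bth-\bth'})$ acting in $\ell^2(\Gamma^\dagger)$. The standard basis of this space is $\{e_{\bth}\}$. For $\bxi\in\R^d$ put
\[
H_V(\bxi)=H_0(\bxi)+V,\qquad H_0(\bxi)e_{\bth}=|\bxi+\bth|^2e_{\bth}.
\]
The eigenvalues $\la_1(\bxi)\le\la_2(\bxi)\le\dots$ of $H_V(\bxi)$ are continuous and $\Gamma^\dagger$-periodic. The range of $\la_j$ is the $j$th spectral band, and the bands make up the spectrum of \eqref{H}; see \cite{RS}.

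Throughout, $\la=\rho^2$ is large. Define
\[
\varkappa(\rho)=\begin{cases}1,&d\not\equiv1\pmod4,\\ (\ln\rho)^{-(5d+11)/2},&d\equiv1\pmod4.\end{cases}
\]

\begin{thm}\label{main}
Let $V$ be real, bounded and $\Gamma$-periodic. If $d\ge6$, assume in addition that $V$ belongs to the H\"older class $C^s$ with $s>(d+1)(d-3)/2$. There is $c>0$, depending only on $\Gamma$, such that for all sufficiently large $\rho$ the interval
\[
\bigl[\rho^2-c\varkappa(\rho)\rho^{\frac{3-d}2},\ \rho^2+c\varkappa(\rho)\rho^{\frac{3-d}2}\bigr]
\]
is contained in at least $c\varkappa(\rho)\rho^{\frac{d-1}2}$ spectral bands. In particular, the spectrum has finitely many gaps.
\end{thm}

Adding a constant to $V$ only shifts the spectrum, so from now on $V_0=0$. Put
\[
N_V(\la,\bk)=\#\{j:\la_j(\bk)\le\la\},\qquad
\hat N_V(\la,\bg)=\int_{\CO}N_V(\la,\bk)e^{i\lu\bg,\bk\ru}d\bk,\quad\bg\in\Gamma,
\]
and let $\nu_V$ be the measure with distribution function $\hat N_V(\cdot,0)$. For $V=0$ and $\bg\ne0$ the coefficient equals
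\[
F_{\bg}(\la):=\int_{|\bxi|^2\le\la}e^{i\lu\bg,\bxi\ru}d\bxi=(2\pi\rho/|\bg|)^{d/2}J_{d/2}(\rho|\bg|).
\]
Standard properties of Bessel functions give
\begin{equation}\label{bessel}
F_{\bg}(\la)=\frac{2(2\pi\rho)^{\frac{d-1}2}}{|\bg|^{\frac{d+1}2}}\Bigl(\sin\bigl(\rho|\bg|-\tfrac{(d-1)\pi}4\bigr)+O(\rho^{-1})\Bigr),
\end{equation}
and $|F_{\bg}(E)|\ll\max(E,0)^{(d-1)/4}$ for all real $E$, uniformly in $\bg\in\Gamma\setminus\{0\}$.

\begin{thm}\label{coef}
Under the assumptions of Theorem \ref{main}, and with $V_0=0$, there is $\sigma>0$ such that:

(a) $\hat N_V(\la,\bg)=F_{\bg}(\la)+O(\rho^{\frac{d-1}2-\sigma})$ uniformly in $\bg\in\Gamma$, $0<|\bg|\le\rho^{1/8}$;

(b) $\nu_V((\la-t,\la+t])\le C_0t\rho^{d-2}+O(\rho^{\frac{d-1}2-\sigma})$ uniformly in $0<t\le1$, where $C_0$ depends only on $d$.
\end{thm}

Constants in $O$, $\ll$, $\asymp$ may depend on $\Gamma$, $V$ and fixed exponents, but not on $\rho$. The symbol $O(\rho^{-\infty})$ means $O(\rho^{-q})$ for every $q$. By $B(r)$ we denote the closed ball of radius $r$ about the origin, and by $\|\cdot\|_2$ the Hilbert--Schmidt norm.

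We now truncate the potential. If $d\le5$, put $a=1/7$. If $d\ge6$, fix $a$ with $(d-3)/(2s)<a<1/(d+1)$. In both cases $a\le1/7$ and $a(d+1)<1$. Let $R\asymp\rho^a$. Take an even function $\beta\in C_0^\infty(B(1))$ with $0\le\beta\le1$ and $\beta=1$ on $B(1/2)$, and define $U$ by $U_{\bth}=\beta(\bth/R)V_{\bth}$. Then $U$ is the convolution of $V$ with a rescaled Schwartz function whose moments of positive order vanish. Hence $\|V\|_\infty,\|U\|_\infty\le v$ for a constant $v\ge1$, and $\|V-U\|_\infty\ll R^{-s}$ if $V\in C^s$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{l1}
\sum_{\bth}|U_{\bth}|\ll R^{d/2}\ll\rho^{1/2}.
\end{equation}
We abbreviate $H(\bxi)=H_U(\bxi)$. Everything in sections 4 and 5 applies also to $U=0$.

Shifting the index by $\bth$ turns $H(\bk)$ into $H(\bk+\bth)$ and commutes with $U$. Therefore, for a bounded function $f$ decaying rapidly at $+\infty$,
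\begin{equation}\label{unfold}
I_{\bg}(f):=\int_{\CO}e^{i\lu\bg,\bk\ru}\tr f(H(\bk)-\la)\,d\bk
=\int_{\R^d}e^{i\lu\bg,\bxi\ru}\lu f(H(\bxi)-\la)e_0,e_0\ru\,d\bxi.
\end{equation}
Note that $|I_{\bg}(f)|\le I_0(|f|)=\int|f(E-\la)|\,d\nu_U(E)$. Comparison with $H_0$ by the min-max principle gives, for $\eta\ge v$,
\begin{equation}\label{crude}
\nu_U([\la-\eta,\la+\eta])\le C(d)\,\eta(\la+\eta)^{d/2-1}.
\end{equation}

Finally, write $\hat f(t)=\int f(E)e^{-itE}dE$ and fix two real Schwartz functions $\psi$ and $\phi$. The transform $\hat\psi$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. The function $\phi$ is non-negative, $\phi\ge1$ on $[-1,1]$, and $\hat\phi$ vanishes outside $[-1,1]$. Put $\psi_t(E)=t\psi(tE)$ and $\phi^\eta(E)=\phi(E/\eta)$. For every $q$,
\begin{equation}\label{conv}
|\phi^\eta*\psi_t(E)|\le C_q\,\eta t\,(1+t|E|)^{-q}\qquad\text{if }\eta t\le16.
\end{equation}
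Set $\tau=\rho^{-3/4}$. A function $f$, depending on $\rho$, will be called \emph{concentrated} if for every $q$ we have $|f(E)|\le C_q(1+\tau|E|)^{-q}$ on $[-3\la/2,\infty)$, with $C_q$ independent of $\rho$.

\section{Lattice points}

The first lemma says that a chain of short lattice steps cannot travel far along a sphere.

\begin{lem}\label{chain}
There is $C_1=C_1(\Gamma)$ with the following property. Suppose that $L\ge1$, $r:=|\bxi_0|\ge C_1L^{d+1}$, and the points $\bxi_0,\dots,\bxi_n$ satisfy
\[
\bxi_{i+1}-\bxi_i\in\Gamma^\dagger\cap B(L),\qquad \bigl||\bxi_i|^2-r^2\bigr|\le L^2.
\]
Then $|\bxi_n-\bxi_0|\le C_1r/L$.
\end{lem}

\begin{proof}
Apply Minkowski's convex body theorem to a cylinder of radius $1/L$ with axis $\R\bxi_0$. It gives a non-zero $\bg\in\Gamma$ within distance $1/L$ of the axis, with $|\bg|\ll L^{d-1}$ and $\lu\bg,\bxi_0\ru\ge0$. If $C_1$ is large, then $L^2|\bg|\le r$. The point $\bet=r\bg/|\bg|$ satisfies $|\bxi_0-\bet|\le2r/(L|\bg|)$.

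We show by induction that $\lu\bg,\bxi_i-\bxi_0\ru=0$. If this holds for some $i$, then $|\bxi_i-\bet|^2-|\bxi_0-\bet|^2=|\bxi_i|^2-r^2$, and so
\begin{equation}\label{cap}
|\bxi_i-\bet|\le\frac{2r}{L|\bg|}+L\le\frac{3r}{L|\bg|}.
\end{equation}
For $\bth=\bxi_{i+1}-\bxi_i$ we obtain
\[
2|\lu\bth,\bet\ru|=\bigl||\bxi_{i+1}|^2-|\bxi_i|^2-|\bth|^2-2\lu\bth,\bxi_i-\bet\ru\bigr|\le3L^2+\frac{6r}{|\bg|}\le\frac{9r}{|\bg|}.
\]
Thus $|\lu\bth,\bg\ru|\le9/2$. This number belongs to $2\pi\Z$, so it is zero, and the induction is complete. The lemma follows from \eqref{cap} with $i=n$, since $|\bg|\gg1$.
\end{proof}

The second lemma supplies a large Fourier coefficient of $N_0$.

\begin{lem}\label{gamma}
There is $c_1=c_1(\Gamma)>0$ such that for each sufficiently large $\rho$ some $\bg\in\Gamma$ with $0<|\bg|\le\rho^{1/8}$ satisfies $|F_{\bg}(\la)|\ge c_1\varkappa(\rho)\rho^{\frac{d-1}2}$.
\end{lem}

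\begin{proof}
Fix linearly independent $\bg_1,\bg_2\in\Gamma$. Suppose first that $d\not\equiv1\pmod4$. Then $\alpha=(d-1)\pi/4$ is at distance at least $\pi/4$ from $\pi\Z$. Since $(2x-\alpha)-2(x-\alpha)=\alpha$, for every $x$ one of the numbers $x-\alpha$, $2x-\alpha$ is at distance at least $\pi/12$ from $\pi\Z$. By \eqref{bessel}, either $\bg_1$ or $2\bg_1$ will do.

Now let $d\equiv1\pmod4$ and $l=\ln\rho$. By \eqref{bessel} it suffices to find $\bg\ne0$ with $|\bg|\le l^5$ and $|\sin\rho|\bg||\ge l^{-3}$. For large $x$,
\[
f(x):=\pi^{-1}|x\bg_1+\bg_2|=\alpha_1x+\alpha_0+p(x),
\]
where $p$ is holomorphic near infinity and $p(x)=\kappa/x+O(|x|^{-2})$ with $\kappa>0$. Put $m=\lceil2l\rceil$, $n=\lceil l^{9/4}\rceil$, $h=\lceil l^{5/2}\rceil$. Then $nh=o(l^5)$. If there is no suitable $\bg$, then $\rho f(j)$ is within $l^{-3}$ of an integer for all integers $1\le j\le11nh$. We shall derive a contradiction.

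The power sums of orders $0,\dots,m-1$ of the subsets of $\{0,\dots,n\}$ form at most $(n+2)^{m^2}<2^{n+1}$ different tuples. So two subsets have the same tuple. This gives $b_0,\dots,b_n\in\{0,\pm1\}$, not all zero, such that $\sum_ib_iQ(i)=0$ for all polynomials $Q$ of degree less than $m$. After a shift of the index, $b_0\ne0$. Put
\[
G(x)=\rho\sum_ib_if(x+ih)=\rho\sum_ib_ip(x+ih).
\]
For integers $j\in[n,10nh]$, the number $G(j)$ is within $\ep:=(n+1)l^{-3}=o(1)$ of an integer.

We claim that $|G(j)|\le\ep$ for all integers $j\ge n$. By Cauchy's estimates, a holomorphic function bounded by $M$ in the disc $|x-j|\le j/2$ differs on $[j,11j/10]$ from its Taylor polynomial of degree $m-1$ at $j$ by at most $2M5^{-m}\le2M\rho^{-3}$. For $j\ge10nh$ we apply this to $p$, and get $|G(j)|\le1/\rho\le\ep$.

For $n\le j<10nh$ we use downward induction. The same estimate, applied to $G$ with $M=\rho(n+1)$, shows that its Taylor polynomial $Q$ at $j$ is within $1/\rho$ of $G$ on $[j,j+J]$, where $J=\lfloor j/10\rfloor\ge4m^2$. On this interval Markov's inequality gives $\max|Q'|\le2m^2J^{-1}\max|Q|\le\frac12\max|Q|$. Hence $\max|Q|\le2\max_{1\le i\le J}|Q(j+i)|$, and the induction hypothesis yields $|G(j)|\le2\ep+2/\rho$. The integer nearest to $G(j)$ is therefore $0$, so $|G(j)|\le\ep$.

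On the other hand,
\[
|G(n)|\ge\rho\Bigl(\frac{\kappa}{2n}-O\Bigl(\frac{\ln n}{h}\Bigr)\Bigr)\gg\rho\, l^{-9/4},
\]
which contradicts the claim.
\end{proof}

\section{Reduction to finite matrices}

In this section $b>0$ is fixed, and $u\in\ell^2(\Gamma^\dagger)$ is any vector supported in $B(R)$ with $\|u\|\le v$. For $\CX\subset\Gamma^\dagger$, let $P_{\CX}$ be the projection onto $\ell^2(\CX)$, and $H_{\CX}(\bxi)$ the compression of $H(\bxi)$ to this subspace. Put $\CS=\Gamma^\dagger\cap B(\rho/4)$.

\begin{lem}\label{finite}
Uniformly in $\rho/2\le|\bxi|\le2\rho$ and $|t|\le\rho^b$,
\[
\|e^{itH(\bxi)}u-e^{itH_{\CS}(\bxi)}u\|=O(\rho^{-\infty}).
\]
\end{lem}

\begin{proof}
We omit $\bxi$ from the notation for operators. Fix an integer $M\ge2$ and put $L=MR$, $T=\rho^b$. The spectra of all $H_{\CX}$ with $\CX\subset\CS$ lie in $[-v,6\la]$. Let $z$ be a complex number at distance $1/T$ from this interval.

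Call $\bth\in\CS$ singular if $\bigl||\bxi+\bth|^2-\operatorname{Re}z\bigr|\le R$. Let $\CC$ be the smallest subset of $\CS$ which contains $\Gamma^\dagger\cap B(R)$ and all singular points within distance $L$ of itself. Let $\CX$ be the set of points of $\CS$ within distance $L$ of $\CC$. Every point of $\CC\setminus B(R)$ is the end of a chain of singular points which starts in $B(R+L)$ and has steps of length at most $L$. Lemma \ref{chain} applies to this chain shifted by $\bxi$, because $2R\le L^2$, $|\bxi+\bth|\asymp\rho$ on $\CS$, and $L^{d+1}=o(\rho)$. It follows that $\CX\subset B(\rho/8)$ for large $\rho$.

Put $w=(H_{\CX}-z)^{-1}u$, so that $\|w\|\le vT$. The set $\CX\setminus\CC$ contains no singular points, and $u$ vanishes on it. Iterating the equation for $w$ on this set, we get
\[
w=\sum_{m=0}^\infty\bigl(-(H_0-z)^{-1}P_{\CX\setminus\CC}U\bigr)^mP_{\CC}w.
\]
The $m$th term has norm at most $(v/R)^mvT$ and is supported within distance $mR$ of $\CC$. The terms with $m<M$ are therefore annihilated by $P_{\CS\setminus\CX}U$, and
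\[
\|(H_{\CS}-z)w-u\|=\|P_{\CS\setminus\CX}Uw\|\ll TR^{-M}.
\]
Let $P'$ be the projection corresponding to $\CS\setminus B(\rho/8)$. Since $P'w=0$, we conclude that $\|P'(H_{\CS}-z)^{-1}u\|\ll T^2R^{-M}$.

The admissible $z$ form a contour of length $O(\la)$, on which $|e^{itz}|\le e$ for $|t|\le T$. Cauchy's formula gives $\|P'e^{itH_{\CS}}u\|\ll\la T^2R^{-M}$. Finally, $(1-P_{\CS})UP_{\CS}=(1-P_{\CS})UP'$, so by Duhamel's formula the norm in the lemma is $O(\la T^3R^{-M})$. As $M$ is arbitrary, the proof is finished.
\end{proof}

\begin{lem}\label{tail}
If $f$ is concentrated and $|\bxi|\notin[3\rho/4,3\rho/2]$, then for every $q$
\[
|\lu f(H(\bxi)-\la)u,u\ru|\ll(\rho+|\bxi|)^{-q}.
\]
\end{lem}

\begin{proof}
Put $r=\rho+|\bxi|$. Then $\bigl||\bxi|^2-\la\bigr|\ge2c'r^2$ with an absolute constant $c'>0$. Each application of $H(\bxi)-|\bxi|^2$ enlarges supports by at most $R$. Hence $\|(H(\bxi)-|\bxi|^2)^nu\|\ll(Rr)^n$ for every fixed $n$. By Chebyshev's inequality, the spectral measure of $H(\bxi)$ associated with $u$ has mass $O((R/r)^{2n})=O(r^{-n})$ at distance more than $c'r^2$ from $|\bxi|^2$. At the remaining points $E$ of the spectrum, $\tau|E-\la|\gg r$, and so $|f(E-\la)|\ll r^{-q}$.
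\end{proof}

The next lemma expresses the absence of returns.

\begin{lem}\label{return}
Let $t_0\ge\tau$. Suppose that $f$ is a concentrated Schwartz function, $\hat f$ is supported in $\{t_0\le|t|\le\rho^b\}$, and $\|\hat f\|_{L^1}\le\rho^b$. Then, uniformly in $|\bg|\le\rho^{1/8}$ and $|t'|\le t_0/16$,
\[
\int_{\R^d}e^{i\lu\bg,\bxi\ru+it'|\bxi|^2}\lu f(H(\bxi)-\la)u,u\ru\,d\bxi=O(\rho^{-\infty}).
\]
In particular, $I_{\bg}(f)=O(\rho^{-\infty})$.
\end{lem}

\begin{proof}
Choose $\alpha\in C_0^\infty(\rho/2,2\rho)$ equal to $1$ on $[3\rho/4,3\rho/2]$, with $|\alpha^{(j)}|\ll\rho^{-j}$. By Lemma \ref{tail} we may insert the factor $\alpha(|\bxi|)$ into the integral. Express $f$ through $\hat f$, apply Lemma \ref{finite}, and pass to polar coordinates $\bxi=r\bom$. It remains to show that $\int\alpha G\,dr=O(\rho^{-\infty})$ uniformly in $\bom$ and $|t|\ge t_0$, where
\[
G(r)=r^{d-1}e^{ir\lu\bg,\bom\ru+it'r^2}\lu e^{itH_{\CS}(r\bom)}u,u\ru.
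\]
The matrix $H_{\CS}(r\bom)$ is a polynomial in $r$, so $G$ is entire.

Let $t>0$; for $t<0$ one uses the lower half-plane instead. If $r\in[\rho/2,2\rho]$ and $0\le y\le1$, the imaginary part of $H_{\CS}((r+iy)\bom)$ is diagonal with entries $2y(r+\lu\bom,\bth\ru)\ge y\rho/2$. Hence $\|e^{itH_{\CS}((r+iy)\bom)}\|\le e^{-y\rho t/2}$. Also $|e^{it'(r+iy)^2}|\le e^{y\rho t/4}$. Since $\rho t\ge\rho^{1/4}$,
\[
|G(r+iy)|\ll\rho^{d-1}e^{y(|\bg|-\rho t/4)}\le\rho^{d-1}e^{-y\rho^{1/4}/8}.
\]
Put $\alpha_n(r,y)=\sum_{j=0}^n\alpha^{(j)}(r)(iy)^j/j!$. Integration by parts gives
\[
\frac d{dy}\int\alpha_n(r,y)G(r+iy)\,dr=-\frac{i(iy)^n}{n!}\int\alpha^{(n+1)}(r)G(r+iy)\,dr=O(\rho^{d-n-1}).
\]
The integral on the left equals $\int\alpha G\,dr$ at $y=0$ and is $O(\rho^{-\infty})$ at $y=1$. Since $n$ is arbitrary, the lemma follows.
\end{proof}

\section{Computation of the Fourier coefficients}

We first extend \eqref{crude} to very short intervals.

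\begin{lem}\label{dos}
There is $C_0=C_0(d)$ such that for large $\rho$ and $\rho^{-d}\le\eta\le v$
\[
\nu_U([\la-\eta,\la+\eta])\le C_0\eta\rho^{d-2}.
\]
\end{lem}

\begin{proof}
By \eqref{conv}, the function $\phi^\eta-\phi^\eta*\psi_\tau$ is concentrated. Its Fourier transform $\eta\hat\phi(\eta t)(1-\hat\psi(t/\tau))$ is supported in $\{\tau\le|t|\le\rho^d\}$ and has bounded $L^1$-norm. Lemma \ref{return} and \eqref{conv} give
\[
\nu_U([\la-\eta,\la+\eta])\le I_0(\phi^\eta)\le C(d)\,\eta\tau\,I_0\bigl((1+\tau|\cdot|)^{-d}\bigr)+O(\rho^{-\infty}).
\]
Summing \eqref{crude} over dyadic intervals, we see that $I_0((1+\tau|\cdot|)^{-d})\le C(d)\tau^{-1}\rho^{d-2}$.
\end{proof}

\begin{lem}\label{trunc}
Uniformly in $\bg\in\Gamma$ with $0<|\bg|\le\rho^{1/8}$,
\[
\hat N_U(\la,\bg)=F_{\bg}(\la)+O(\rho^{\frac{d-2}2}).
\]
\end{lem}

\begin{proof}
Let $\chi$ be the indicator of $[-2\la,0]$, so that $\hat N_U(\la,\bg)=I_{\bg}(\chi)$. For $t>0$ and every $q$,
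\begin{equation}\label{step}
|\chi(E)-\chi*\psi_t(E)|\le C_q(1+t|E|)^{-q},\qquad E\ge-3\la/2.
\end{equation}
Put $T=\rho^d$ and $g=\chi*\psi_\tau$. Lemma \ref{dos}, \eqref{crude} and dyadic summation give
\[
|I_{\bg}(\chi-\chi*\psi_T)|\ll I_0\bigl((1+T|\cdot|)^{-d}\bigr)\ll\rho^{d-2}/T=\rho^{-2}.
\]
By \eqref{step}, the function $\chi*\psi_T-g$ is concentrated. Its Fourier transform is $O(1/|t|)$ and is supported in $\{\tau\le|t|\le2T\}$. So Lemma \ref{return} applies, and
\begin{equation}\label{smooth}
\hat N_U(\la,\bg)=I_{\bg}(g)+O(\rho^{-2}).
\end{equation}

The transform $\hat g$ is smooth and compactly supported. Integrating the Dyson series for $e^{itH(\bxi)}$ against it, we obtain
\[
\lu g(H(\bxi)-\la)e_0,e_0\ru=\sum_{n\ge0}\ \sum_{\bth_1,\dots,\bth_{n-1}}\ \prod_{j=1}^nU_{\bth_{j-1}-\bth_j}\int_{\Delta_n}g^{(n)}\Bigl(\sum_{j=0}^ns_j|\bxi+\bth_j|^2-\la\Bigr)ds.
\]
Here $\bth_0=\bth_n=0$, and the simplex $\Delta_n=\{s_j\ge0,\ \sum s_j=1\}$ has total mass $1/n!$. We have
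\[
\sum_js_j|\bxi+\bth_j|^2=|\bxi+\bet|^2+p,\qquad\bet=\sum_js_j\bth_j,\quad p=\sum_js_j|\bth_j-\bet|^2\ge0.
\]
Since $g^{(n)}=\chi*\psi_\tau^{(n)}$,
\begin{multline*}
\Bigl|\int e^{i\lu\bg,\bxi\ru}g^{(n)}(|\bxi+\bet|^2+p-\la)\,d\bxi\Bigr|\\
=\Bigl|\int\psi_\tau^{(n)}(E)\bigl(F_{\bg}(\la+E-p)-F_{\bg}(-\la+E-p)\bigr)dE\Bigr|\ll(3\tau)^n\rho^{\frac{d-1}2},
\end{multline*}
uniformly in $n$, $\bet$ and $p$. We used the bound stated after \eqref{bessel} and the estimate $\int|\psi^{(n)}(x)|(1+|x|)^ddx\ll3^n$, which holds because $\hat\psi$ is smooth and supported in $[-2,2]$. In the same way, the integral of the modulus of the first integrand is $O((3\tau)^n\rho^d)$. This justifies substituting the series into \eqref{unfold} and integrating term by term.

The term $n=1$ vanishes because $U_0=0$. By \eqref{l1}, the terms $n\ge2$ contribute
\[
\ll\rho^{\frac{d-1}2}\sum_{n\ge2}\frac1{n!}\Bigl(3\tau\sum_{\bth}|U_{\bth}|\Bigr)^n\ll\rho^{\frac{d-2}2}.
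\]
The term $n=0$ is the value of $I_{\bg}(g)$ for the zero potential. By \eqref{smooth} with $U=0$, it equals $F_{\bg}(\la)+O(\rho^{-2})$.
\end{proof}

\section{Bounded potentials}

In this section $3\le d\le5$ and $V$ is merely bounded. We estimate the effect of $V-U$ on the counting function. Put $\de=\rho^{-3/2}$, $\Lambda=\rho^{7/4}$, and, suppressing the dependence on $\bk$,
\[
A=H_0(\bk)-\la,\qquad A_1=A+U,\qquad B_y=|A|+y,\qquad P=\one(|A|\le\Lambda).
\]

\begin{lem}\label{hs}
Let $X$ be a real bounded $\Gamma$-periodic function with $X_0=0$, and let $[X]^2=\sum_{\bth\ne0}|X_{\bth}|^2/|\bth|$. For non-negative functions $f_1,f_2$,
\begin{equation}\label{two}
\int_{\CO}\tr\bigl(f_1(A)Xf_2(A)X\bigr)d\bk\ll[X]^2\int f_1(x)(\la+|x|)^{\frac{d-3}2}dx\int f_2(x)\,dx.
\end{equation}
If $y\ge\de$ and $K=B_y^{-1/2}XB_y^{-1/2}$, then
\begin{equation}\label{K}
\|K-PKP\|\le2\|X\|_\infty\rho^{-1/8},\qquad\int_{\CO}\|PKP\|_2^2\,d\bk\ll[X]^2\rho^{d-3}\ln^2\rho.
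\end{equation}
\end{lem}

\begin{proof}
The left side of \eqref{two} equals $\sum_{\bth}|X_{\bth}|^2\int f_1(x)f_2(x')\,d\bxi$, where $x=|\bxi|^2-\la$ and $x'=|\bxi+\bth|^2-\la$. Let $\bxi^\perp$ be the component of $\bxi$ orthogonal to $\bth$. After integration over its direction, $d\bxi$ becomes a constant multiple of $|\bth|^{-1}|\bxi^\perp|^{d-3}dx\,dx'$. Since $|\bxi^\perp|^2\le\la+x$, this proves \eqref{two}. The second estimate in \eqref{K} is a special case of \eqref{two}. The first holds because $\|B_y^{-1/2}\|\le\de^{-1/2}$ and $\|(1-P)B_y^{-1/2}\|\le\Lambda^{-1/2}$.
\end{proof}

We need a version of \eqref{two} in which one copy of $A$ is replaced by $A_1$.

\begin{lem}\label{mixed}
If $\de\le\eta\le v$ and $\eta\le y\le4\Lambda$, then
\[
\int_{\CO}\bigl\|\one(|A_1|\le\eta)\,U\,\one(|A|\le y)\bigr\|_2^2\,d\bk\ll\eta y\rho^{d-3}\ln^2\rho.
\]
\end{lem}

\begin{proof}
Put $h=\min(y,v)$, $t_0=16/h$, $\Phi=\phi^y(A)^{1/2}$ and $u=Ue_0$. As in \eqref{unfold}, the left side is at most
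\[
\int_{\CO}\tr\bigl(\Phi U\phi^\eta(A_1)U\Phi\bigr)d\bk=\int_{\R^d}\phi^y(|\bxi|^2-\la)\lu\phi^\eta(H(\bxi)-\la)u,u\ru\,d\bxi.
\]
The function $\phi^y(x)$ is a superposition, with bounded total mass, of exponentials $e^{it'x}$ with $|t'|\le1/y\le t_0/16$. Apply Lemma \ref{return} to $f=\phi^\eta-\phi^\eta*\psi_{t_0}$. It allows us to replace $\phi^\eta$ by $\phi^\eta*\psi_{t_0}$, with an error $O(\rho^{-\infty})$. By \eqref{conv}, the new function is $O(\eta h/(E^2+h^2))$. It is therefore enough to prove that
\begin{equation}\label{Z}
\int_{\CO}\|Z\|_2^2\,d\bk\ll\frac yh\rho^{d-3}\ln^2\rho,\qquad Z:=(A_1-ih)^{-1}U\Phi.
\end{equation}

If $h=v$, then $\|(A_1-iv)^{-1}(A-iv)\|\le2$. Thus \eqref{Z} follows from \eqref{two} with $f_1=\phi^y$ and $f_2(x)=(x^2+v^2)^{-1}$.

Let $h=y$. The identity $Z=\Phi-(A_1-iy)^{-1}(A-iy)\Phi$ shows that $\|Z\|\ll1$. Write $K=B_y^{-1/2}UB_y^{-1/2}=K'+K''$, where $K''$ is the part of $PKP$ corresponding to eigenvalues of modulus greater than $1/4$. The rank $n$ of $K''$ is at most $16\|PKP\|_2^2$, and $\|K'\|\le1/2$ by \eqref{K}. The operator $J=(A-iy)B_y^{-1}$ satisfies $\|J^{-1}\|\le\sqrt2$, so $\|(J+K')^{-1}\|\le5$.

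Given a vector $x$, put $z=(J+K')^{-1}B_y^{-1/2}U\Phi x$. The condition $K''z=0$ defines a subspace of vectors $x$ of codimension at most $n$. On this subspace $Zx=B_y^{-1/2}z$, because $A_1-iy=B_y^{1/2}(J+K)B_y^{1/2}$. Consequently,
\begin{align*}
\|Z\|_2^2&\ll n+y^{-1}\|B_y^{-1/2}U\Phi\|_2^2\\
&\le n+y^{-1}\tr\bigl(\phi^y(A)UPB_y^{-1}U\bigr)+v^2(y\Lambda)^{-1}\tr\phi^y(A).
\end{align*}
By Lemma \ref{hs}, the integrals of the first two terms are $O(\rho^{d-3}\ln^2\rho)$. The integral of the third is $O(\rho^{d-2}/\Lambda)$. This proves \eqref{Z}.
\end{proof}

Now we can compare the weights $B:=|A|+\de$ and $B_*:=|A_1|+\de$.

\begin{lem}\label{Y}
The operator $Y=B^{1/2}B_*^{-1/2}$ is a sum $Y_1+Y_2$ with
\[
\|Y_1\|\ll1,\qquad\int_{\CO}\|Y_2\|_2^2\,d\bk\ll\rho^{d-3}\ln^4\rho.
\]
\end{lem}

\begin{proof}
Let $Q=\one(|A_1|\le v)$. We have $A^2\le2(|A_1|+v)^2$, and so $|A|\le\sqrt2(|A_1|+v)$ by operator monotonicity of the square root. Hence $\|Y(1-Q)\|\ll1$. If $x=Qx$, then $\|Ax\|\le2v\|x\|$, and
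\[
\|(1-P)B^{1/2}x\|^2\le2\Lambda^{-1}\|Ax\|^2\le\de\|x\|^2.
\]
Hence $\|(1-P)YQ\|\le1$.

It remains to consider $PYQ$. For $i,j\ge0$ put
\[
P_j=P\,\one(2^j\de\le B<2^{j+1}\de),\qquad Q_i=Q\,\one(2^i\de\le B_*<2^{i+1}\de).
\]
Only $O(\ln\rho)$ of these projections are non-zero. We have $PYQ=\sum_{i,j}Y_{ji}$, where $Y_{ji}=B^{1/2}P_jQ_iB_*^{-1/2}$. The blocks with a fixed value of $j-i$ have orthogonal ranges and orthogonal initial spaces, so their sum has norm at most $2^{(j-i+1)/2}$. The sum of all blocks with $j\le i+1$ thus has norm $O(1)$. We include it in $Y_1$ together with the two operators estimated above, and put $Y_2=\sum_{j\ge i+2}Y_{ji}$.

If $A_1w=Ew$ and $Ae_{\bth}=E'e_{\bth}$, then $(E-E')\lu w,e_{\bth}\ru=\lu Uw,e_{\bth}\ru$. When $w$ and $e_{\bth}$ lie in the ranges of $Q_i$ and $P_j$ with $j\ge i+2$, we have $|E-E'|\ge2^{j-1}\de$. Therefore
\[
\|Y_{ji}\|_2^2\ll2^{j-i}\|P_jQ_i\|_2^2\ll2^{j-i}(2^j\de)^{-2}\|Q_iUP_j\|_2^2.
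\]
Apply Lemma \ref{mixed} with $\eta=\min(2^{i+1}\de,v)$ and $y=2^{j+1}\de$. It shows that the integral of the right side is $O(\rho^{d-3}\ln^2\rho)$. There are $O(\ln^2\rho)$ blocks, and they are orthogonal in the Hilbert--Schmidt class.
\end{proof}

\begin{lem}\label{rough}
We have
\[
\int_{\CO}|N_V(\la,\bk)-N_U(\la,\bk)|\,d\bk\ll\rho^{d-3}R^{-1/3}\ln^4\rho.
\]
\end{lem}

\begin{proof}
Put $W=V-U$, $K=B^{-1/2}WB^{-1/2}$ and $\ep=R^{-1/3}\asymp\rho^{-1/21}$. The coefficients $W_{\bth}$ vanish for $|\bth|\le R/2$, so $[W]^2\ll R^{-1}=\ep^3$.

By Lemma \ref{Y}, $\|Yz\|^2\le\ep^{-1}\|z\|^2$ on a subspace of codimension $O(\ep\|Y_2\|_2^2)$. By \eqref{K}, $|\lu Kz,z\ru|\le\frac12\ep\|z\|^2$ on a subspace of codimension $O(\ep^{-2}\|PKP\|_2^2)$. Since $B_*^{-1/2}WB_*^{-1/2}=Y^*KY$, it follows that
\[
|\lu Wx,x\ru|\le\tfrac12\lu B_*x,x\ru
\]
on a subspace of the form domain of codimension $n\ll\ep\|Y_2\|_2^2+\ep^{-2}\|PKP\|_2^2$.

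The non-positive eigenvalues of $A_1\mp\frac12B_*$ correspond to the eigenvalues of $A_1$ not exceeding $\pm\de$. The min-max principle now gives
\[
N_U(\la-\de,\bk)-n\le N_V(\la,\bk)\le N_U(\la+\de,\bk)+n.
\]
By Lemmas \ref{hs} and \ref{Y}, the integral of our bound for $n$ is $O(\ep\rho^{d-3}\ln^4\rho)$. By Lemma \ref{dos}, $\nu_U([\la-\de,\la+\de])\ll\rho^{d-7/2}$, which is smaller.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{coef}]
Take $R=\rho^a$. The previous sections require only $R\asymp\rho^a$, so they apply with the same $U$ at every energy $\la'\in[\la-1,\la+1]$. We claim that for such $\la'$ and some $\sigma\in(0,1/2]$
\begin{equation}\label{compare}
\int_{\CO}|N_V(\la',\bk)-N_U(\la',\bk)|\,d\bk\ll\rho^{\frac{d-1}2-\sigma}.
\end{equation}
If $d\le5$, then $d-3\le(d-1)/2$, and \eqref{compare} follows from Lemma \ref{rough}. If $d\ge6$, put $\eta=\|V-U\|_\infty+\rho^{1-d}$. Then $N_V(\la',\bk)$ lies between $N_U(\la'-\eta,\bk)$ and $N_U(\la'+\eta,\bk)$. By Lemma \ref{dos}, the integral in \eqref{compare} is $O(\rho^{d-2-as}+\rho^{-1})$. Our choice of $a$ ensures that $d-2-as<(d-1)/2$.

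Part (a) follows from \eqref{compare} and Lemma \ref{trunc}. Part (b) follows from \eqref{compare} with $\la'=\la\pm t$ and Lemma \ref{dos} with $\eta=\max(t,\rho^{-d})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c=\min\{1,\,c_1/(4C_0),\,c_1/|\CO|\}$ and $t=c\varkappa(\rho)\rho^{(3-d)/2}\le1$. Put
\[
n_+=\max_{\bk}N_V(\la-t,\bk),\qquad n_-=\min_{\bk}N_V(\la+t,\bk).
\]
If $n_-<j\le n_+$, the continuous function $\la_j$ takes a value not exceeding $\la-t$ and a value greater than $\la+t$. So the $j$th band contains $[\la-t,\la+t]$, and it suffices to bound $n_+-n_-$ from below.

Let $D(\bk)=N_V(\la+t,\bk)-N_V(\la-t,\bk)$. Monotonicity in the energy gives $n_--D(\bk)\le N_V(\la,\bk)\le n_++D(\bk)$, that is,
\[
\Bigl|N_V(\la,\bk)-\frac{n_++n_-}2\Bigr|\le\frac{n_+-n_-}2+D(\bk).
\]
Take $\bg$ from Lemma \ref{gamma}. Since $e^{i\lu\bg,\bk\ru}$ has zero mean over $\CO$, we obtain
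\[
|\hat N_V(\la,\bg)|\le\tfrac12|\CO|(n_+-n_-)+\nu_V((\la-t,\la+t]).
\]
Theorem \ref{coef}, Lemma \ref{gamma} and the relation $\rho^{-\sigma}=o(\varkappa(\rho))$ now imply
\[
n_+-n_-\ge\frac2{|\CO|}\bigl(c_1-C_0c-o(1)\bigr)\varkappa(\rho)\rho^{\frac{d-1}2}\ge c\varkappa(\rho)\rho^{\frac{d-1}2}
\]
for large $\rho$. This proves the theorem when $V_0=0$. The general case follows by shifting the energy and halving $c$.
\end{proof}

\end{document}
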